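\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\rr{\mathfrak{r}}
\def\FF{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\BB{\mathcal{B}}
\def\XX{\mathcal{X}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\avg}{avg}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
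\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Rational points on quadratic twists of\\ subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue in arbitrary dimension of Granville's conjecture that almost all quadratic twists of a hyperelliptic curve have only trivial rational points. Let $A$ be an abelian variety over a number field $F$ whose $2$-torsion is absolutely irreducible and satisfies two further group-theoretic conditions. Let $X \subsetneq A$ be a closed subvariety, of codimension at least two if $F = \Q$. Then $100\%$ of the twists $A_d$ have no non-zero rational point on $X$. For a hyperelliptic curve of genus $g$ given by a polynomial with Galois group $S_{2g+1}$ or $A_{2g+1}$, it follows that on $100\%$ of twists every closed point of degree at most $g-2$ is fixed by the hyperelliptic involution. If $F \neq \Q$, the same holds in degree $g-1$.
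\end{abstract}

\maketitle

\section{Introduction}

Granville \cite{Granville} conjectured that if $C/\Q$ is a hyperelliptic curve of genus at least 2, then $100\%$ of its quadratic twists have no rational points besides Weierstrass points. Shnidman \cite{Shnidman} obtained a positive proportion of such twists when the Jacobian has real multiplication and a suitable 3-isogeny, by showing that a positive proportion of the twisted Jacobians have rank 0. Much more is now known about ranks. Smith \cite{Smith1, Smith2} proved that $100\%$ of twists have rank at most 1 for a large class of abelian varieties, and Goldfeld's conjecture for elliptic curves over $\Q$ follows from \cite{Smith3, OpenAI}. The question about curves has been answered too. By \cite[Thm.\ 1.1]{NewPoints}, a curve of genus at least 2 gains new points over only a density zero set of quadratic extensions.

For varieties of higher dimension, and hence for points of higher degree on curves, rank bounds do not settle the matter. One typically expects half of all twists to have a point of infinite order, and one must show that none of its multiples lies on the variety.

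\begin{question}\label{question}
Let $X$ be a proper closed subvariety of a simple abelian variety $A$. Is it true that $100\%$ of the quadratic twists of $A$ have no rational point of infinite order on $X$?
\end{question}

We know of no earlier result that answers this for $\dim X > 1$, apart from special $X$ which are handled by a local obstruction or by reduction to a curve. In this paper we answer it for a large class of pairs $(A,X)$, with no condition on $X$ other than its dimension.

\subsection{Twists and the $2$-torsion module}
Let $F$ be a number field of degree $n$, with absolute Galois group $G_F$, and let $A/F$ be an abelian variety of dimension $g$. For $d \in F^\times/F^{\times2}$ with quadratic character $\chi_d$, the rational points of the twist $A_d$ are
\[A_d(F) = \{P \in A(\bar F) : \gamma P = \chi_d(\gamma) P \text{ for all } \gamma \in G_F\}.\]
As in \cite{Shnidman}, we order twists by the product $H(d)$ of the norms of the primes at which $d$ has odd valuation. Densities and percentages refer to this ordering. Put $V = A[2]$ and $K = F(V)$.

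\begin{assumption}\label{assump} We assume throughout that:
\begin{enumerate}
\item $V$ is an irreducible $\F_2[G_F]$-module.
\item Some element of $G_F$ fixes no non-zero vector of $V$.
\item A class in $H^1(\Gal(K/F), V)$ which vanishes on every cyclic subgroup is zero.
\end{enumerate}
\end{assumption}

We write $e = \dim_{\F_2} \End_{G_F}(V)$, so that $e = 1$ if $V$ is absolutely irreducible. The assumption holds with $e = 1$ for the Jacobian of a generic hyperelliptic curve of odd degree. It holds with $e = g$ for certain Jacobians with real multiplication. See Section \ref{examples}.

\subsection{Main results}

\begin{theorem}\label{main}
Let $X \subset A$ be a closed subvariety over $F$ with $n(g - \dim X) > e$. Then for $100\%$ of $d \in F^\times/F^{\times 2}$, no non-zero point of $A_d(F)$ lies on $X$.
\end{theorem}

When $e = 1$, this covers every proper subvariety if $F \neq \Q$, and every subvariety of codimension at least 2 if $F = \Q$. The variety $X$ may contain all of $A[2]$, so there need not be any local obstruction. Nothing is assumed about Tate--Shafarevich groups.

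Theorem \ref{main} gives diophantine stability, in the sense of Mazur and Rubin \cite{MR}, for almost all quadratic extensions. It thus yields a version of \cite[Thm.\ 1.1]{NewPoints} in higher dimension.

\begin{theorem}\label{stability}
Let $X \subset A$ be a closed subvariety over $F$ with $n(g - 2\dim X) > e$. Then $X(F(\sqrt d)) = X(F)$ for $100\%$ of $d$.
\end{theorem}

Both results come from a theorem on the position of the Selmer group in 2-adic space. Let $T$ be the 2-adic Tate module of $A$, let $T_d = T \otimes \chi_d$, and let
\[\Sel(d) = \Q_2 \otimes \varprojlim_k \Sel_{2^k}(A_d) \subset H^1(F, T_d \otimes \Q).\]
There are finitely many possibilities for the restrictions $\chi_v$ of $\chi_d$ at the places $v \mid 2$. We call $(\chi_v)_{v \mid 2}$ the {\it dyadic type} of $d$. For $d$ of a fixed dyadic type, localization is a map
\[\loc \colon \Sel(d) \to \HH = \bigoplus_{v \mid 2} H^1_f(F_v, T \otimes \chi_v \otimes \Q)\]
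to a fixed $\Q_2$-vector space of dimension $gn$. Here $H^1_f$ is the span of the Kummer image. Let $\Lambda \subset \HH$ be the lattice of classes represented by integral cocycles. A {\it cone} is a subset $B \subset \HH$ stable under multiplication by $\Q_2$. We write $B_k$ for the image of $B \cap \Lambda$ in $\Lambda/2^k\Lambda$.

\begin{theorem}\label{cones}
Fix a dyadic type, a cone $B \subset \HH$, and $k \geq 1$. The set of $d$ of this type for which some non-zero $s \in \Sel(d)$ has $\loc(s) \in B$ has upper density at most
\[C_A \cdot 2^{(e-1)k} \cdot \frac{\#B_k}{\#(\Lambda/2^k\Lambda)},\]
where $C_A$ depends only on $A/F$.
\end{theorem}

So when $e = 1$, Selmer classes point in a given set of directions no more often than Haar measure predicts, up to a constant. This is the behavior suggested by the models of \cite{BKLPR}.

\subsection{Points of low degree on hyperelliptic curves}
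Let $C \colon y^2 = f(x)$ have genus $g$ and involution $\iota$. A closed point of $C_d \colon dy^2 = f(x)$ is fixed by $\iota$ exactly when it is a Weierstrass point or the full preimage of a closed point of $\P^1$. Every twist has infinitely many of the latter, in every even degree. We show that in low degree there are usually no others.

\begin{theorem}\label{curves}
Let $f \in F[x]$ have degree $2g+1 \geq 5$ and Galois group $S_{2g+1}$ or $A_{2g+1}$. Put $m_0 = g-2$ if $F = \Q$, and $m_0 = g-1$ otherwise. Then for $100\%$ of $d$, every closed point of $C_d$ of degree at most $m_0$ is fixed by $\iota$. In particular, $\infty$ is the only closed point of odd degree at most $m_0$.
\end{theorem}

The degree $g-1$ is the natural limit. By Riemann--Roch, any twist whose Jacobian has positive rank has a closed point of degree at most $g$ that is not fixed by $\iota$. For curves over $\Q$ with Galois group $S_{2g+1}$, Smith \cite[Thm.\ 3.8]{Smith2} used his rank bound to limit the number of points of degree one.

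Our results leave some cases of Question \ref{question} open. We do not treat divisors over $\Q$, because a generic 2-adic line can meet a hypersurface. Also, Assumption \ref{assump}(3) is a real restriction: it fails if $\Gal(K/F) = \mathrm{Sp}_{2g}(\F_2)$ with $g \geq 2$, because of the torsor of theta characteristics \cite{PR}.

\subsection{Method}
The idea of combining Chabauty's method at 2 with equidistribution of Selmer elements is due to Poonen and Stoll \cite{PS}. They use 2-Selmer groups in the family of all odd degree hyperelliptic curves, and obtain a proportion that tends to 1 with the genus. To reach $100\%$ for a fixed $A$, we need information modulo every power of 2.

We write Selmer classes as solutions of linear equations, one for each prime dividing $d$, and count solutions one binary digit at a time. The $j$th digit is controlled by a symbol depending on $j+1$ primes, modulo terms that depend on fewer. This principle, and its use on product sets of twists, are due to Smith \cite{Smith1}. We implement it with Fox derivatives, in the spirit of \cite{Morishita}, and a first moment computation modeled on Heath-Brown's \cite{HB}. This lets us follow the localization at 2 through every level. The proof does not rely on the theorems of \cite{Smith1, Smith2}.

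Section \ref{equations} sets up the equations, and Section \ref{boxes} divides the twists into product sets. Section \ref{cancellation} contains the main estimate. The theorems are proved in Sections \ref{counting} and \ref{points}.

\section{Equations for Selmer classes}\label{equations}

\subsection{Notation and duality}
Fix a finite set $S$ of places of $F$ containing the archimedean places, the places above 2 and the places of bad reduction, such that $\O_{F,S}$ is a principal ideal domain. For each prime $\p \notin S$, choose a generator $\pi_\p$ of $\p\O_{F,S}$. Write its quadratic character as
\[\chi_\p = 1 - 2\varepsilon_\p, \qquad \varepsilon_\p \colon G_F \to \{0,1\}.\]
Every $d$ is uniquely of the form $u\prod_{\p \mid D}\pi_\p$, where $u \in \O_{F,S}^\times/\O_{F,S}^{\times 2}$ and $D$ is a squarefree ideal prime to $S$. We have $N(D) \leq H(d) \ll N(D)$.

Fix a decomposition group $G_v \subset G_F$ for each place $v$. For $\p \notin S$, fix a Frobenius lift $\sigma_\p \in G_\p$, and an element $\tau_\p$ of inertia that generates tame inertia. If $M$ is a finite $\F_2[G_F]$-module, we put $M^* = \Hom(M,\F_2)$. An isogeny $A \to \hat A$ that is not divisible by 2 is injective on $V$, by irreducibility. Hence $V^* \simeq V$. Note also that $V^{G_F} = 0$.

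Suppose $M$ is unramified at $\p \notin S$. Evaluation at $\tau_\p$ identifies $H^1(F_\p,M)/H^1_{\rm ur}(F_\p,M)$ with $M^{\sigma_\p}$. The local Tate pairing of $c' \in H^1(F_\p,M^*)$ with an unramified class $c \in H^1(F_\p, M)$ is
\begin{equation}\label{tate}
\langle c'(\tau_\p), c(\sigma_\p)\rangle \in \F_2.
\end{equation}
For local conditions $\mathcal L_v \subset H^1(F_v,M)$, almost all unramified, we will use the Greenberg--Wiles formula \cite[Thm.\ 8.7.9]{NSW}:
\begin{equation}\label{GW}
\frac{\#\Sel_{\mathcal L}(M)}{\#\Sel_{\mathcal L^\perp}(M^*)} = \frac{\#H^0(F,M)}{\#H^0(F,M^*)}\prod_v \frac{\#\mathcal L_v}{\#H^0(F_v,M)}.
\end{equation}

\subsection{Cocycles on a free group}
Let $\Omega$ be the maximal pro-2 extension of $K$, and put $G = \Gal(\Omega/F)$. Each $T_d$ is a $G$-module. A continuous cocycle from $G_F$ to a pro-2 $G$-module factors through $G$, since $\Omega$ has no quadratic extension.

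Let $K'$ be the compositum of the quadratic extensions of $K$ unramified outside $S$. Choose a finite set $\XX_0 \subset G_F$ generating $\Gal(K'/F)$. For $v \in S$, choose a finite set $\XX_v$ of topological generators of $G_v$ \cite[Thm.\ 7.4.1]{NSW}.

\begin{lemma}
The set $\XX_0$ and the elements $\tau_\p$, for $\p \notin S$, topologically generate $G$.
\end{lemma}

\begin{proof}
Let $G'$ be the closed subgroup they generate. Let $G_1 = \Gal(\Omega/K)$, with Frattini quotient $\bar G_1$. The kernel of $\bar G_1 \to \Gal(K'/K)$ is generated by the $G$-conjugates of the $\tau_\p$. In $\bar G_1$ these are $G'$-conjugates, since $G$ acts through $\Gal(K/F)$. As $G'$ surjects onto $\Gal(K'/F)$, it follows that $G' \cap G_1$ surjects onto $\bar G_1$. So $G'$ contains the pro-2 group $G_1$, and $G' = G$.
\end{proof}

Let $\FF$ be the free profinite group on the disjoint union of $\XX_0$, the $\XX_v$, and the $\tau_\p$ (converging to 1). It surjects onto $G$. We fix a lift to $\FF$ of each $\sigma_\p$ and give it the same name.

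A cocycle on $\FF$ with values in a pro-2 $G$-module may be assigned arbitrary values on the generators, almost all zero. For a generator $s$, let $\omega \mapsto \mu_{\omega,s}$ be the cocycle $\FF \to \Z_2[[G]]$ with value 1 at $s$ and 0 at the other generators. This is the Fox derivative. Any cocycle $c$ as above satisfies
\begin{equation}\label{fox}
c(\omega) = \sum_s \mu_{\omega,s} \cdot c(s).
\end{equation}
We view $\mu_{\omega,s}$ as a $\Z_2$-valued measure on $G$. Call $c$ {\it global} if it factors through $G$, that is, if it vanishes on $\ker(\FF \to G)$.

\begin{lemma}\label{finite index}
Let $M$ be a finite $\F_2[G]$-module, unramified outside a finite set $\Sigma \supset S$, all of whose composition factors are isomorphic to $V$. Let $Z_\Sigma(M)$ be the group of cocycles $c \colon \FF \to M$ with $c(\tau_\p) \in M^{\sigma_\p}$ for all $\p \notin \Sigma$. The global cocycles form a subgroup of $Z_\Sigma(M)$ whose index is bounded in terms of $\#M$ and $\#\Sigma$.
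\end{lemma}

\begin{proof}
The map $Z_\Sigma(M) \to \bigoplus_{\p \notin \Sigma}M^{\sigma_\p}$ has bounded kernel. So it suffices to bound the index of the image of the global cocycles. Apply (\ref{GW}) with relaxed conditions at $\Sigma$, and again with relaxed conditions at any larger finite set. Comparing the two formulas bounds this index by $\#H^1(G_{F,\Sigma},M^*)$. That order is bounded by d\'evissage, because $\#H^1(G_{F,\Sigma},V) \leq \#H^1(G_{F,S},V)\cdot(\#V)^{\#\Sigma}$.
\end{proof}

In particular, we may fix $\nu_1,\dots,\nu_h \in \ker(\FF \to G)$ such that any element of $Z_S(V)$ vanishing at $\nu_1, \dots, \nu_h$ is global.

\subsection{The equations}
Fix $d$. For $v \in S$, let $Z_v^0$ be the module of cocycles $G_v \to T_d$ whose class is torsion. It is free of rank $2g - \mathrm{rank}\, H^0(F_v,T_d)$. This rank is $2g$, $g$, or $0$, according as $v$ is finite, real, or complex.

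For $v \nmid 2$ put $Z_v = Z_v^0$. This contains every cocycle, since $H^1(F_v,T_d\otimes \Q) = 0$. For $v \mid 2$, let $Z_v$ be the module of cocycles $G_v \to T_d$ whose rational class lies in $H^1_f$. For $\p \mid D$, let $T_\p \subset T$ be the preimage of $V^{\sigma_\p}$. Define
\[P = T^{\XX_0} \oplus \bigoplus_{v \in S} Z_v \oplus \bigoplus_{\p \mid D} T_\p.\]
Projection to the dyadic components gives a surjection $\loc \colon P \to \Lambda$. For $t \in P$ we write $\bar t_\p$ for the image of $t_\p$ in $V$.

An element $t \in P$ defines a cocycle $c_{t,d} \colon \FF \to T_d$. Its values on $\XX_0$ and $\XX_v$ are given by the corresponding components of $t$. Its value at $\tau_\p$ is $t_\p$ if $\p \mid D$, and 0 otherwise. For $\p \mid D$, put
\[R_\p(t,d) = c_{t,d}(\sigma_\p) - \tfrac12\left(t_\p - \chi_d(\sigma_\p)\sigma_\p t_\p\right) \in T.\]
Here and below, $\gamma t_\p$ denotes the untwisted action on $T$. We call $t \in P/2^jP$ a {\it solution modulo $2^j$} for $d$ if all $c_{t,d}(\nu_i)$ and all $R_\p(t,d)$ vanish modulo $2^jT$.

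\begin{lemma}\label{solutions}
Suppose $0 \neq s \in \Sel(d)$ and $\loc(s)$ lies in a cone $B$. Then there are at least $2^{k-1}(\#V)^k$ solutions $t$ modulo $2^k$ with $\loc(t) \in B_k$, all having the same vector $(\bar t_\p)_{\p \mid D}$. Moreover, there is a non-zero class in $H^1(F,V)$ which is unramified outside $S$ and $D$, and locally trivial at each $\p \mid D$ with $\bar t_\p = 0$.
\end{lemma}

\begin{proof}
The group $H^1(F,T_d)$ is torsion-free, since $V^{G_F} = 0$. After scaling, $s$ is represented by a cocycle $c \colon G \to T_d$ whose class is not divisible by 2. We have $c(\tau_\p) = 0$ for $\p \nmid D$.

For $\p \mid D$, the restriction of $c$ to $G_\p$ is a coboundary in $T_d \otimes \Q$, say $c(\gamma) = x - \chi_d(\gamma)\gamma x$. Thus $c(\tau_\p) = 2x$, and the integrality of $c(\sigma_\p)$ shows that $2x \in T_\p$. Hence $c = c_{t,d}$ for some $t \in P$ with all $R_\p(t,d) = 0$. If $\bar t_\p = 0$ then $x \in T$, so the reduction of $c$ modulo 2 is a class of the required kind.

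The same applies to $\lambda c + \partial x'$, for $\lambda \in \Z_2^\times$ and $x' \in T_d$, and $\bar t_\p$ is unchanged. Modulo $2^k$, this cocycle determines $\lambda$ modulo $2^k$, because $H^1(F,T_d)/2^k$ injects into $H^1(F,T_d/2^k)$. It then determines $x'$ modulo $2^k$, because $V^{G_F} = 0$. This gives the stated number of solutions.
\end{proof}

\section{Boxes of twists}\label{boxes}

Fix $k \geq 1$, and a constant $U$ that is large in terms of $k$. We consider twists with $N(D) \leq Q$, where $Q \to \infty$, and put
\[\ell = \log\log Q, \qquad y = \exp(\ell^2).\]
Any fixed positive power of $y$ eventually exceeds any fixed power of $\log Q$. Unless stated otherwise, implied constants may depend on $A/F$, $k$, and $U$.

A prime outside $S$ is {\it small} if its norm is at most $y$, and {\it large} otherwise. Let $D_0$ be the product of the small primes dividing $D$, and put $d_0 = u\prod_{\p \mid D_0}\pi_\p$. Call $\p$ {\it silent} if $V^{\sigma_\p} = 0$. Silent primes have positive density, by Assumption \ref{assump}(2).

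\subsection{Typical twists}

\begin{definition}\label{typical}
We say $d$ is {\it typical} if:
\begin{enumerate}
\item[(a)] $D$ has at most $2\ell$ prime factors, and $D_0$ has at most $\sqrt\ell$.
\item[(b)] $D$ has at least $k$ silent prime factors with norm in $(y, y^U]$.
\item[(c)] $D$ has at least $\ell/(2[K:F])$ large prime factors that split completely in $K$.
\item[(d)] No non-zero class in $H^1(F,V)$ is both unramified outside $S$ and $D_0$, and locally trivial at every large prime factor of $D$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{most typical}
The number of atypical $d$ with $N(D) \leq Q$ is $O(Q/\log U) + o(Q)$, where the first implied constant is independent of $U$.
\end{lemma}

\begin{proof}
Conditions (a), (b), and (c) are handled by the Tur\'an--Kubilius inequality and the Chebotarev density theorem for $K/F$. Indeed, the sum of $1/N(\p)$ is $O(\log \ell)$ over the small primes, and is asymptotic to a positive multiple of $\log U$ over the silent primes with norm in $(y,y^U]$.

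For (d), fix $D_0$ with at most $\sqrt\ell$ prime factors. There are $\exp(O(\sqrt\ell))$ non-zero classes $s$ unramified outside $S$ and $D_0$. Let $\mathcal P_s$ be the set of large primes of norm at most $\sqrt Q$ at which $s$ is locally non-trivial. We claim that, uniformly in $s$ and $D_0$,
\begin{equation}\label{many}
\sum_{\p \in \mathcal P_s} \frac1{N(\p)} \gg \ell.
\end{equation}
For the finitely many $s$ inflated from $\Gal(K/F)$, this follows from Assumption \ref{assump}(3) and Chebotarev.

Any other $s$ cuts out a Galois extension $K_s/F$ with $[K_s : K] = \#V$. The logarithm of its discriminant is $O(\ell^{5/2})$. The class $s$ is locally non-trivial at each large prime that splits completely in $K$ but not in $K_s$. The convexity bound \cite[Thm.\ 4]{Rademacher} gives $\zeta_{K_s}(1 + 1/\log Q) \ll \ell^{O(1)}\log Q$. Taking logarithms, the sum of $1/N(\p)$ over primes of norm at most $Q$ that split completely in $K_s$ is at most $\ell/[K_s:F] + O(\log \ell)$. The corresponding sum for $K$ is $\ell/[K:F] + O(1)$. This proves (\ref{many}).

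By the upper bound sieve, the number of $D$ with small part $D_0$ and no prime factor in $\mathcal P_s$ is $\ll Q\exp(-c\ell)/N(D_0)$, for some $c > 0$. Now sum over $s$ and $D_0$, using $\sum 1/N(D_0) \ll \log y = \ell^2$. The total is $o(Q)$.
\end{proof}

\subsection{Boxes}
Put $\eta = 1/\log Q$, and cover $(y,Q]$ by the intervals $(y(1+\eta)^m, y(1+\eta)^{m+1}]$. Fix $d_0$, with $D_0$ as in (a). We divide the large primes $\p$ into {\it cells} according to:
\begin{itemize}
\item the interval containing $N(\p)$, and the image of $\sigma_\p$ in $\Gal(K/F)$;
\item the restrictions of $\chi_\p$ to $G_v$, for $v \in S$ and for $v \mid D_0$;
\item the images in $\End_{\F_2}(V)$ of $\mu_{\omega,\tau_\p}$, for $\omega \in \{\nu_1,\dots,\nu_h\} \cup \{\sigma_\q : \q \mid D_0\}$.
\end{itemize}
There are $O((\log Q)^3)$ cells. A cell whose interval has right endpoint $Y$ is {\it thin} if it has fewer than $Y/(\log Q)^4$ elements. A {\it box} is a set
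\[\BB = \Big\{d_0\prod_{i \in J}\pi_{\p_i} : \p_i \in \mathcal P_i\Big\} \simeq \prod_{i \in J}\mathcal P_i,\]
where the $\mathcal P_i$ are cells which are not thin and lie in distinct intervals. We also require that $\BB$ contain a typical twist with $N(D) \leq Q$.

\begin{proposition}\label{cover}
The boxes are disjoint, and all their elements have $N(D) \leq 2Q$. They contain all but $o(Q)$ of the typical twists with $N(D) \leq Q$.
\end{proposition}

\begin{proof}
The first two claims are clear, since $(1+\eta)^{2\ell} \leq 2$. The sum of $1/N(\p)$ over one interval is $O(\eta)$. So only $O(Q\eta\ell)$ ideals $D$ have two prime factors in the same interval. For fixed $D_0$, the sum of $1/N(\p)$ over all thin cells is $O(1/\log Q)$. Summing over $D_0$, only $O(Q\ell^2/\log Q)$ twists have a prime in a thin cell.
\end{proof}

From now on we fix a box $\BB$. All estimates will be uniform in $\BB$. The module $P$ is the same for all $d \in \BB$, and has rank $O(\ell)$. For $i \in J$ we write $t_i$, $R_i$, $V_i$, and $V_i^*$ for $t_{\p_i}$, $R_{\p_i}$, $V^{\sigma_{\p_i}}$, and $(V^*)^{\sigma_{\p_i}}$. We collect the remaining equations into
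\[\Phi(t,d) = \left(c_{t,d}(\nu_1),\dots,c_{t,d}(\nu_h), (R_\q(t,d))_{\q \mid D_0}\right).\]
By (\ref{fox}) and the definition of cells, the reduction of $\Phi$ modulo 2 is a linear map $\bar\Phi$ on $P/2P$ that does not depend on $d \in \BB$.

\begin{proposition}\label{kernel}
At most $2^{-gn}(\#V)^{\#J + 1}$ elements $t \in P/2P$ satisfy $\bar\Phi(t) = 0$ and $\loc(t) \in 2\Lambda$.
\end{proposition}

\begin{proof}
We compute using a typical $d \in \BB$. For $\q \mid D_0$, the proof of Lemma \ref{solutions} identifies $T_\q$ with the module $Z^0_\q$ of all cocycles $G_\q \to T_d$, which has rank $2g$.

Let $v \in S$ or $v \mid D_0$. Then $Z_v^0/2Z_v^0$ injects into the group of cocycles $G_v \to V$, and its image contains the coboundaries. It therefore defines a local condition $\mathcal L_v \subset H^1(F_v,V)$, with
\[\frac{\#\mathcal L_v}{\#H^0(F_v,V)} = \frac{\#(Z^0_v/2Z^0_v)}{\#V}.\]
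This ratio is $1$, $2^{-g}$, or $2^{-2g}$, according as $v$ is finite, real, or complex. The product of these ratios is $2^{-gn}$.

Take the relaxed condition at each $\p_i$, and the unramified condition elsewhere. The dual Selmer group vanishes, by Definition \ref{typical}(d) and $V^* \simeq V$. So (\ref{GW}) gives $\#\Sel_{\mathcal L}(V) = 2^{-gn}\prod_i \#V_i$. Each of these classes contains $\#V$ cocycles.

Now let $t$ be as in the statement. Its component at each $v \in S$ lies in $Z_v^0/2Z_v^0$. The reduction $\bar c$ of $c_{t,d}$ is global, by the choice of the $\nu_i$. At $v \in S$ and at $v \mid D_0$, it restricts to the local cocycle given by $t$, since the two agree on generators. So the class of $\bar c$ lies in $\Sel_{\mathcal L}(V)$. Finally, $\bar c$ determines every component of $t$ except the $t_i$. It also determines $\bar t_i$, which leaves $\#V/\#V_i$ choices for $t_i$. Multiplying these counts gives the bound.
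\end{proof}

\section{Reciprocity and cancellation}\label{cancellation}

Let $W = \prod_{i \in J}V_i^*$. For $t \in P$, $w \in W$, and distinct $a, b \in J$, put
\[\beta_{ab}(\gamma) = \langle w_b, \gamma\bar t_a\rangle + \langle \gamma w_a, \bar t_b\rangle \in \F_2, \qquad \gamma \in G.\]
Note that $\beta_{ba}(\gamma) = \beta_{ab}(\gamma^{-1})$. We say $w$ is {\it orthogonal} to $t$ if every $\beta_{ab}$ vanishes identically. The {\it support} of $t$ is $\{i \in J : \bar t_i \neq 0\}$.

\begin{lemma}\label{orthogonal}
If $t$ has non-empty support, then at most $\#V$ elements of $W$ are orthogonal to $t$. If the support has at least two elements, then at most $2^e$ are.
\end{lemma}

\begin{proof}
Let $\bar t_a \neq 0$. Orthogonality gives $\langle w_b, \alpha \bar t_a\rangle = \langle \alpha w_a, \bar t_b\rangle$ for all $\alpha \in \F_2[G]$ and $b \neq a$. As $\bar t_a$ generates $V$, the vector $w_a$ determines $w$.

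Suppose also that $\bar t_b \neq 0$ for some $b \neq a$. If $\alpha\bar t_a = 0$, then $\langle \gamma\alpha w_a,\bar t_b\rangle = 0$ for all $\gamma$, and so $\alpha w_a = 0$. Thus $\bar t_a \mapsto w_a$ extends to an element of $\Hom_G(V,V^*)$, a group of order $2^e$.
\end{proof}

For $1 \leq j \leq k$, let $\mathbf 1_j(t,d)$ be the indicator function of the conditions
\[\Phi(t,d) \equiv 0 \pmod{2^j}, \qquad R_i(t,d) \equiv 0 \pmod{2^{j-1}} \quad \text{for all } i \in J.\]
Define
\[S_j(t,w) = \avg_{d \in \BB}\ \mathbf 1_j(t,d)\,(-1)^{\sum_i \langle w_i,\, R_i(t,d)/2^{j-1}\rangle}.\]
The main estimate of the paper is the following.

\begin{proposition}\label{key}
There is a constant $c > 0$ such that $S_j(t,w) \ll y^{-c}$ whenever $w$ is not orthogonal to $t$.
\end{proposition}

We will reduce this to a bilinear estimate of a standard kind; compare \cite[\S21]{FI}.

\begin{lemma}\label{bilinear}
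Fix $C \geq 1$, and let $Y \geq 2$. Let $L$ be a number field of degree at most $C$ and absolute discriminant at most $Y^C$. Let $\Psi$ be a set of at most $Y^C$ distinct Hecke characters of $L$ of order at most $2$, whose conductors have norm at most $Y^C$. Then for any complex numbers $|b_\q| \leq 1$, indexed by the primes of $L$,
\[\sum_{\psi \in \Psi}\Big|\sum_{N(\q) \leq Y} b_\q\psi(\q)\Big| \ll (\#\Psi)^{1-c}\,Y(\log Y)^{C},\]
where $c > 0$ and the implied constant depend only on $C$.
\end{lemma}

\begin{proof}
Let $m$ be a large integer and $Z = Y^m$. Consider the sum $\sum_{\mathfrak a}\psi(\mathfrak a)\psi'(\mathfrak a)\exp(-N(\mathfrak a)/Z)$ over integral ideals. For $\psi = \psi'$ it is $O(Z(\log Z)^{C})$, since the number of ideals of a given norm is bounded by the $[L:\Q]$-fold divisor function. For $\psi \neq \psi'$, Mellin inversion and the convexity bound on the critical line \cite[Thm.\ 5]{Rademacher} show that it is $O(Z^{1/2}Y^{C'})$, with $C'$ depending only on $C$.

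Take $m \geq 2(C + C')$. By duality,
\[\sum_{\psi \in \Psi}\Big|\sum_{N(\mathfrak a) \leq Z}x_{\mathfrak a}\psi(\mathfrak a)\Big|^2 \ll Z(\log Z)^C\sum_{\mathfrak a}|x_{\mathfrak a}|^2\]
for all complex $x_{\mathfrak a}$. Apply this to the $m$th power of the inner sum in the lemma, for which $\sum |x_{\mathfrak a}|^2 \ll Y^m$. H\"older's inequality then gives the result, with $c = 1/(2m)$.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{key}$]
Choose $a \neq b$ with $\beta_{ab} \neq 0$, labeled so that $\mathcal P_b$ lies in the later interval. Let $Y$ be the right endpoint of that interval. By Definition \ref{typical}(b), we may choose a set $J_0 \subset J$ of $j - 1$ indices whose cells consist of silent primes of norm at most $2y^U$. For $i \in J_0$ we have $\bar t_i = 0$ and $w_i = 0$. In particular $a, b \notin J_0$.

We fix $\p_i$ for all $i \notin J_0 \cup \{a,b\}$, and bound the average over the remaining $j+1$ variables
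\[\p = \p_a, \qquad \q = \p_b, \qquad \rr_i = \p_i \quad (i \in J_0).\]

\medskip
{\it Step 1: the terms that involve every variable.}
For $I \subset J$ put $\varepsilon_I = \prod_{i \in I}\varepsilon_{\p_i}$, so that $\chi_d = \chi_{d_0}\sum_I(-2)^{\#I}\varepsilon_I$. Let $t_s$ be the value of $c_{t,d}$ at a generator $s$. By (\ref{fox}),
\begin{equation}\label{expand1}
c_{t,d}(\omega) = \sum_s\sum_{I \subset J}(-2)^{\#I}\int_G \chi_{d_0}(\gamma)\,\varepsilon_I(\gamma)\,\gamma t_s\ d\mu_{\omega,s}(\gamma).
\end{equation}
Similarly, writing $\sigma = \sigma_{\p_i}$,
\begin{equation}\label{expand2}
R_i(t,d) = c_{t,d}(\sigma) - \tfrac12\left(t_i - \chi_{d_0}(\sigma)\sigma t_i\right) - \sum_{I \neq \emptyset}(-2)^{\#I - 1}\chi_{d_0}(\sigma)\,\varepsilon_I(\sigma)\,\sigma t_i.
\end{equation}

If $\omega$ is fixed, a term of (\ref{expand1}) depends only on the primes indexed by $I$, and on one more prime if $s$ is some $\tau_{\p_i}$. Also, $\chi_d$ is constant on the box at the primes of $D_0$. So $\Phi$ is a sum of terms of the form $2^m$ times a function of at most $m+1$ primes. Likewise $R_i$ is a sum of terms of the form $2^m$ times a function of at most $m + 2$ primes.

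It follows that $\Phi$ modulo $2^j$ and $R_i$ modulo $2^{j-1}$ are sums of functions of at most $j$ primes. We detect their vanishing with additive characters. This writes $\mathbf 1_j(t,d)$ as an average of products of functions of modulus 1, each of which omits one of our $j+1$ variables.

Lift each $w_i$ to $\Hom(T,\Z_2)$. On the support of $\mathbf 1_j$, the sign in $S_j(t,w)$ is the value at $\sum_i\langle w_i,R_i\rangle$ of a faithful character of $\Z/2^j\Z$. A term of (\ref{expand2}) that survives modulo $2^j$ and involves all $j+1$ variables has coefficient $\pm 2^{j-1}$, and each variable occurs in it exactly once. Such a term depends on $w$ and $t$ only modulo 2. Since $w_i = 0$ and $\bar t_i = 0$ on $J_0$, each $\rr_i$ must occur through $\varepsilon_I$.

The product of the contributions of these terms is therefore $(-1)^{\Theta_E(\p,\q)}$, with $E = \prod_{i \in J_0}\varepsilon_{\rr_i}$ and
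\begin{equation}\label{theta}
\begin{split}
\Theta_E(\p,\q) ={}& \int_G E(\gamma)\langle w_b,\gamma\bar t_a\rangle\, d\mu_{\sigma_\q,\tau_\p}(\gamma) + \int_G E(\gamma)\langle w_a,\gamma\bar t_b\rangle\, d\mu_{\sigma_\p,\tau_\q}(\gamma)\\
&+ \langle w_b,\bar t_b\rangle E(\sigma_\q)\varepsilon_\p(\sigma_\q) + \langle w_a,\bar t_a\rangle E(\sigma_\p)\varepsilon_\q(\sigma_\p) \ \in \F_2.
\end{split}
\end{equation}
All other terms omit a variable. So it suffices to bound the average of $(-1)^{\Theta_E}$ against a product of $j+1$ functions bounded by 1, one omitting each variable.

\medskip
{\it Step 2: Cauchy--Schwarz.}
Split this average into $4^{j-1}$ pieces, according to the values of all $\varepsilon_{\rr_i}(\sigma_\p)$ and $\varepsilon_{\rr_i}(\sigma_\q)$. These conditions can be absorbed into the functions omitting $\q$ and $\p$, respectively.

For each $i \in J_0$ in turn, apply Cauchy--Schwarz with $\rr_i$ as the inner variable. This removes the function omitting $\rr_i$, and replaces $\rr_i$ by a pair $\rr_i,\rr_i'$. Since $\Theta_E$ is linear in $E$, the $2^{j-1}$th power of the absolute value of each piece is at most
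\begin{equation}\label{after CS}
\avg_{(\rr_i,\rr_i')_i}\Big|\avg_{\p,\q}\ \alpha(\p)\alpha'(\q)(-1)^{\Theta_E(\p,\q)}\Big|, \qquad \text{where now } E = \prod_{i \in J_0}(\varepsilon_{\rr_i} + \varepsilon_{\rr_i'}).
\end{equation}
Here $\alpha$ and $\alpha'$ are bounded by 1 and depend on the $\rr_i, \rr_i'$.

Let $\Delta = \F_2^{J_0}$, and map $G$ to $\Delta$ by the characters $\varepsilon_{\rr_i} + \varepsilon_{\rr_i'}$. Because of the splitting, $\alpha$ and $\alpha'$ are supported on primes whose Frobenius is trivial in $\Delta$. We consider only such $\p$ and $\q$ from now on. The tuples with some $\rr_i = \rr_i'$ contribute $O((\log Q)^4/y)$ to (\ref{after CS}). So we fix a tuple with all $\rr_i \neq \rr_i'$, and bound the inner average.

\medskip
{\it Step 3: reciprocity.}
If $j \geq 2$, then $E(\sigma_\p) = E(\sigma_\q) = 0$, and the second line of (\ref{theta}) vanishes. If $j = 1$, then $E = 1$. In that case Hilbert reciprocity for $(\pi_\p,\pi_\q)$ shows that $\varepsilon_\p(\sigma_\q) + \varepsilon_\q(\sigma_\p)$ is constant on the box. In both cases the second line is $\delta\varepsilon_\p(\sigma_\q)$ plus a constant, where $\delta \in \F_2$ and $\delta = 0$ if $j \geq 2$.

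Let $M = V \otimes \F_2[\Delta]$ with the diagonal action, and identify $M^*$ with $V^* \otimes \F_2[\Delta]$ using the standard basis. These modules are unramified outside $\Sigma = S \cup \{\rr_i,\rr_i' : i \in J_0\}$. Let $\mathbf u = (1,\dots,1) \in \Delta$, so that $E(\gamma) = 1$ exactly when $\gamma$ maps to $\mathbf u$. For $i \in \{a,b\}$ put
\[t_i' = \bar t_i \otimes [0] \in M, \qquad w_i' = w_i \otimes [\mathbf u] \in M^*.\]
Then $\sigma_\p$ fixes $t_a'$ and $w_a'$, while $\sigma_\q$ fixes $t_b'$ and $w_b'$. Define cocycles on $\FF$ by
\[\xi_\p(\tau_\p) = t_a', \qquad \zeta_\p(\tau_\p) = w_a', \qquad \xi_\q(\tau_\q) = t_b',\]
each vanishing on all other generators. They lie in $Z_\Sigma(M)$ or $Z_\Sigma(M^*)$. By (\ref{fox}), the first line of (\ref{theta}) equals
\[\langle w_b', \xi_\p(\sigma_\q)\rangle + \langle w_a',\xi_\q(\sigma_\p)\rangle.\]

By Lemma \ref{finite index}, we can divide the primes $\p$ into boundedly many classes so that $\xi_\p - \xi_{\p_0}$ and $\zeta_\p - \zeta_{\p_0}$ are global whenever $\p,\p_0$ are in the same class. We can likewise divide the primes $\q$ so that $\xi_\q - \xi_{\q_0}$ is global and locally trivial at every place of $\Sigma$. It suffices to treat one class of each kind. Fix base points $\p_0$ and $\q_0$ in these classes.

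The local Tate pairings of $\zeta_\p - \zeta_{\p_0}$ with $\xi_\q - \xi_{\q_0}$ sum to zero. Only $\p,\p_0,\q,\q_0$ can contribute, and (\ref{tate}) gives
\[\sum_{\omega \in \{\sigma_\p,\sigma_{\p_0}\}}\langle w_a', (\xi_\q - \xi_{\q_0})(\omega)\rangle = \sum_{\omega \in \{\sigma_\q,\sigma_{\q_0}\}}\langle(\zeta_\p - \zeta_{\p_0})(\omega), t_b'\rangle.\]
Each sum is read as having two terms, so both sides vanish if $\p = \p_0$ or $\q = \q_0$. It follows that, up to adding a function of $\p$ and a function of $\q$, we have $\Theta_E(\p,\q) = \psi_\p(\sigma_\q)$, where
\[\psi_\p(\gamma) = \langle w_b', (\xi_\p - \xi_{\p_0})(\gamma)\rangle + \langle(\zeta_\p - \zeta_{\p_0})(\gamma), t_b'\rangle + \delta\varepsilon_\p(\gamma), \qquad \gamma \in G_F.\]

\medskip
{\it Step 4: the $\psi_\p$ are distinct characters.}
Let $L$ be the fixed field of the common stabilizer of $t_b'$ and $w_b'$. The cocycle relation shows that $\psi_\p$ is a homomorphism on $G_L$. It is unramified outside $\Sigma \cup \{\p,\p_0\}$. The field $L$ does not depend on $\p$ or $\q$, has bounded degree, and is unramified over $F$ outside $\Sigma$. So its discriminant, and the norm of the conductor of $\psi_\p$, are at most $Y^{O(1)}$. Since $G_\q \subset G_L$, the element $\sigma_\q$ is a Frobenius at a prime of $L$ above $\q$ of norm $N(\q)$.

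Let $\p \neq \p_0$. For $\gamma \in G_F$, the element $\gamma\tau_\p\gamma^{-1}$ acts trivially on $M$, and
\[\psi_\p(\gamma\tau_\p\gamma^{-1}) = \langle w_b',\gamma t_a'\rangle + \langle\gamma w_a',t_b'\rangle + \delta = E(\gamma)\beta_{ab}(\gamma) + \delta.\]
We claim this is non-zero for some $\gamma$. If $\delta = 0$, choose $\gamma$ with $\beta_{ab}(\gamma) = 1$. Multiplying it by suitable $\tau_{\rr_i}$, which act trivially on $V$, makes $E(\gamma) = 1$. If $\delta = 1$, then $E = 1$, and we need $\beta_{ab}$ not to be identically 1. If it were, the submodule of $V \oplus V^*$ generated by $(\bar t_a,w_a)$ would have a non-zero quotient with trivial action, which is impossible.

So $\psi_\p$ is ramified at a prime above $\p$, whereas $\psi_{\p'}$ is not for $\p' \neq \p$. Hence the $\psi_\p$ are pairwise distinct. Lemma \ref{bilinear} now bounds the inner average in (\ref{after CS}) by
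\[O\left((\#\mathcal P_a)^{-c}\,\frac{Y}{\#\mathcal P_b}\,(\log Q)^{O(1)}\right).\]
Neither cell is thin, so this is $O(y^{-c/2})$. Taking $2^{j-1}$th roots proves the proposition.
\end{proof}

\section{The Selmer groups of the quadratic twists}\label{counting}

We keep the box $\BB$. Fix $z \in \Lambda$. Let $N_j$ be the average over $d \in \BB$ of the number of solutions $t$ modulo $2^j$ such that $\loc(t) \equiv z \pmod{2^j}$ and the support of $t$ has at least two elements.

\begin{proposition}\label{moment}
For $1 \leq j \leq k$, we have $N_j \leq (2^{e - gn}\#V)^j + o(1)$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of $t \in P/2^jP$ satisfying the conditions on $\loc(t)$ and on the support. Detecting the last digit of each $R_i$ by characters of $V$ gives
\begin{equation}\label{fourier}
N_j = (\#V)^{-\#J}\sum_{t \in \mathcal T}\ \sum_{w \in (V^*)^J} S_j(t,w),
\end{equation}
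where $S_j(t,w)$ is defined by the same formula for all $w \in (V^*)^J$.

Replace $t_i$ by $t_i + 2^jx$, with $x \in T$. This preserves $\mathcal T$ and $\mathbf 1_j$. Modulo $2^j$ it changes only $R_i$, by $2^{j-1}(1 - \sigma_{\p_i})x$. So the sum over $t$ vanishes unless each $w_i$ is fixed by $\sigma_{\p_i}$, and we may restrict (\ref{fourier}) to $w \in W$.

There are $(\log Q)^{O(1)}$ pairs $(t,w)$, since $P$ has rank $O(\ell)$. By Proposition \ref{key}, the non-orthogonal pairs contribute $o(1)$. Lemma \ref{orthogonal} then gives
\[N_j \leq 2^e(\#V)^{-\#J}\avg_{d \in \BB}\sum_{t \in \mathcal T}\mathbf 1_j(t,d) + o(1).\]
If $\mathbf 1_j(t,d) = 1$, then $t$ reduces to a solution modulo $2^{j-1}$. Two such $t \in \mathcal T$ with the same reduction differ by $2^{j-1}$ times an element counted in Proposition \ref{kernel}. Hence
\[N_j \leq 2^{e-gn}\#V\cdot N_{j-1} + o(1),\]
where we put $N_0 = 1$. The result follows by induction.
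\end{proof}

\begin{lemma}\label{one}
The proportion of $d \in \BB$ having a solution modulo $2$ whose support has exactly one element is $o(1)$.
\end{lemma}

\begin{proof}
Repeat the preceding argument with $j = 1$, taking for $\mathcal T$ the set of all $t \in P/2P$ whose support has one element. By Lemma \ref{orthogonal}, the average number of solutions in $\mathcal T$ is at most $(\#V)^{1 - \#J}\#\mathcal T + o(1)$. By Definition \ref{typical}(a),
\[\#\mathcal T \leq \exp(O(\sqrt\ell))\prod_{i \in J}\frac{\#V}{\#V_i}.\]
By Definition \ref{typical}(c), we have $\prod_i \#V_i \geq (\#V)^{\ell/(2[K:F])}$. So the average is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{cones}$]
Call $d$ {\it bad} if it lies in the set described in the theorem. Let $\BB$ be a box of the given dyadic type, and let $d \in \BB$ be bad and typical. Lemma \ref{solutions} provides $2^{k-1}(\#V)^k$ solutions modulo $2^k$ with $\loc(t) \in B_k$, all with the same support. This support is non-empty, by the last part of that lemma and Definition \ref{typical}(d). By Lemma \ref{one}, it has at least two elements, except for a proportion $o(1)$ of the box.

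Now sum Proposition \ref{moment} over representatives $z$ for $B_k$. We find that the proportion of $d \in \BB$ that are bad and typical is at most
\[\frac{\#B_k\,(2^{e-gn}\#V)^k}{2^{k-1}(\#V)^k} + o(1) = 2\cdot 2^{(e-1)k}\frac{\#B_k}{2^{gnk}} + o(1).\]
By Proposition \ref{cover}, the boxes have $O(Q)$ elements in total. There are $\gg Q$ twists with $H(d) \leq Q$, and all of them have $N(D) \leq Q$. These two implied constants depend only on $F$ and $S$.

Together with Lemma \ref{most typical} and Proposition \ref{cover}, this gives the bound in the theorem with an additional term $O(1/\log U)$. Let $U \to \infty$.
\end{proof}

\begin{remark}
Suppose $e \leq gn$, and take for $B$ a subspace of codimension $e$. The bound in Theorem \ref{cones} is then $C_A2^{-k}$. So for $100\%$ of $d$, the map $\loc$ is injective and $\dim \Sel(d) \leq e$. For $e = 1$, the bound on the dimension is the one established by Smith \cite{Smith1, Smith2} under closely related hypotheses.
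\end{remark}

\section{Rational points on twists}\label{points}

\begin{proof}[Proof of Theorem $\ref{main}$]
Replacing $X$ by $X \cup (-X)$, we may assume $X$ is symmetric, so that it can be twisted along with $A$.

We first dispose of torsion points. Reduction at two good primes of different residue characteristics bounds the order of a torsion point of $A$ defined over a quadratic extension of $F$. So there are finitely many such points. Each non-zero one lies in $A_d(F)$ for at most one $d$, since $V^{G_F} = 0$. Thus $A_d(F)$ is torsion-free for all but finitely many $d$.

Fix a dyadic type, and consider the $\Q_2$-varieties
\[\mathcal A = \prod_{v \mid 2}\Res_{F_v/\Q_2}A_{\chi_v} \ \supset\ \mathcal Y = \prod_{v \mid 2}\Res_{F_v/\Q_2}X_{\chi_v}.\]
The dimension of $\mathcal Y$ is $m = n\dim X$. The Kummer map $\kappa \colon \mathcal A(\Q_2) \to \HH$ is the logarithm followed by a linear isomorphism. So it is a local analytic isomorphism with finite kernel. Let $B = \Q_2\cdot\kappa(\mathcal Y(\Q_2))$. A point of infinite order in $A_d(F)$ which lies on $X$ gives a non-zero class $s \in \Sel(d)$ with $\loc(s) \in B$.

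We claim that $\#B_k \ll 2^{(m+1)k}$, with a constant independent of $k$. Let $\mathcal A'$ be the blow-up of $\mathcal A$ at the points of $\ker\kappa$, and let $\mathcal Y'$ be the strict transform of $\mathcal Y$. As $\kappa$ is a chart at each point of $\ker\kappa$, the map $x \mapsto [\kappa(x)]$ extends to an analytic map
\[\mathcal A'(\Q_2) \to \P(\HH).\]
This map is Lipschitz, since its source is compact.

A closed analytic subset of $\Z_2^r$ of dimension at most $m$ has $O(2^{mk})$ residues modulo $2^k$ \cite[Thm.\ 8]{Serre}. Applying this in finitely many charts, we can cover $\mathcal Y'(\Q_2)$ by $O(2^{mk})$ balls of radius $2^{-k}$. So the lines making up $B$ have $O(2^{mk})$ distinct images in $\Lambda/2^k\Lambda$. Each image has $2^k$ elements, and the claim follows.

By Theorem \ref{cones}, the twists of this type with a point of infinite order on $X$ have upper density
\[\ll 2^{(e-1)k}\,2^{(m + 1 - gn)k} = 2^{(e - n(g - \dim X))k}.\]
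This tends to 0 as $k \to \infty$. There are finitely many dyadic types, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{stability}$]
Let $x \in X(F(\sqrt d))$ be a point not defined over $F$, and let $x'$ be its conjugate. Then $x - x'$ is a non-zero point of $A_d(F)$. It lies on the closed subvariety $X - X$, which has dimension at most $2\dim X$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proposition}\label{low degree}
Let $C/F$ be a hyperelliptic curve whose Jacobian $A$ satisfies Assumption $\ref{assump}$, and let $m \geq 1$ satisfy $n(g - m) > e$. Then for $100\%$ of $d$, every closed point of $C_d$ of degree $m$ is fixed by $\iota$.
\end{proposition}

\begin{proof}
Let $X \subset A$ be the image of $\mathrm{Sym}^mC$ under $\mathcal D \mapsto [\mathcal D - \iota \mathcal D]$, so that $\dim X \leq m$. A closed point of $C_d$ of degree $m$ gives an effective divisor $\mathcal D$ on $C_{\bar F}$. An element $\gamma \in G_F$ sends $\mathcal D$ to $\mathcal D$ or $\iota \mathcal D$, according as $\chi_d(\gamma)$ is $1$ or $-1$. So $[\mathcal D - \iota \mathcal D]$ is a point of $A_d(F)$ on $X$. For $100\%$ of $d$, Theorem \ref{main} forces every such point to be zero.

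Suppose that $\mathcal D$ is linearly equivalent to $\iota \mathcal D$ but not equal to it. Then $\mathcal D$ moves in a pencil. On a hyperelliptic curve, an effective divisor of degree at most $g$ which moves contains a fiber $x + \iota x$. So the distinct closed points $\mathcal D$ and $\iota \mathcal D$ of $C_d$ share a geometric point, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{curves}$]
By Proposition \ref{low degree}, it is enough to verify Assumption \ref{assump} with $e = 1$. Put $r = 2g+1$, and let $\Gamma$ be the Galois group of $f$. The module $V$ is the space of vectors of even weight in the permutation module $\F_2^r$, and $\F_2^r = \F_2 \oplus V$.

Any non-zero vector of $V$ differs from its image under a suitable 3-cycle by a vector of weight 2. The vectors of weight 2 form one orbit and span $V$, so $V$ is irreducible. Double transitivity gives $\dim \End_\Gamma(\F_2^r) = 2$, so $e = 1$. An $r$-cycle is even and fixes no non-zero vector of $V$.

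Finally, let $\Gamma_1$ be the stabilizer of a root. Shapiro's lemma gives
\[H^1(\Gamma,\F_2) \oplus H^1(\Gamma,V) \simeq H^1(\Gamma_1,\F_2).\]
The first and last groups both have order 2 if $\Gamma = S_r$, and are both trivial if $\Gamma = A_r$. So $H^1(\Gamma,V) = 0$.

For the last assertion, a closed point of odd degree fixed by $\iota$ is a Weierstrass point. The only one other than $\infty$ has degree $2g+1$.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
The polynomial $x^r - x - 1$ has Galois group $S_r$ over $\Q$ \cite{Osada}. Take $r = 11$, so that $g = 5$. By Theorem \ref{curves}, for $100\%$ of squarefree integers $d$, the curve
\[C_d \colon dy^2 = x^{11} - x - 1\]
has no affine point over $\Q$ or over any cubic field, and all its affine quadratic points have rational $x$-coordinate. Let $X$ be the image of $\mathrm{Sym}^2C$ in the Jacobian of $C \colon y^2 = x^{13} - x - 1$. By Theorem \ref{stability}, this surface gains no new points over $100\%$ of quadratic fields.
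\end{example}

The next example has real multiplication, as in \cite{Shnidman}, but needs no 3-isogeny.

\begin{example}
Let $r = 2g+1 \geq 5$ be a prime such that 2 is inert in $F_0 = \Q(\zeta_r + \zeta_r^{-1})$. Define $f_r \in \Z[x]$ by $f_r(z + z^{-1}) = z^r + z^{-r}$, and let $F$ be a number field strictly containing $F_0$. The Jacobian $A$ of
\[C \colon y^2 = f_r(x) + a\]
has real multiplication by $F_0$ \cite{TTV}. For $a \in F$ outside a thin set, the Galois group of $f_r(x) + a$ is dihedral of order $2r$.

For such $a$, the module $V \otimes \bar\F_2$ is the sum of the $g$ distinct irreducible two-dimensional representations of this group. Since 2 is inert in $F_0$, they are permuted transitively by $\Gal(\bar\F_2/\F_2)$. So $V$ is irreducible and $e = g$. The normal subgroup of order $r$ fixes no non-zero vector of $V$, which gives the other two parts of Assumption \ref{assump}.

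Since $n \geq 2g > e$, Theorem \ref{main} answers Question \ref{question} for every proper closed subvariety of $A$ over $F$. By Proposition \ref{low degree}, for $100\%$ of $d$ every closed point of $C_d$ of degree less than $g$ is fixed by $\iota$.
\end{example}

\end{document}
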